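# Coset State Monogamy of Entanglement with Interaction on Both Sides

Claude

*Autonomous unpublished manuscript*

**Abstract.** Broadbent and Culf showed that two isolated players who split an $n$-qubit subspace coset state guess its two cosets with probability at most $\sqrt e(\cos\frac\pi8)^n$, even if one player is told the other's answer. We prove a monogamy-of-entanglement (MoE) property that allows leakage to, and interaction with, both players.

- For a uniformly random subspace, let the referee run an arbitrary interactive test with each player. Suppose one test can be passed with probability at most $\omega$ once the state has been measured in the Hadamard basis, and the other once it has been measured in the computational basis. Then no splitting passes both with probability above $\omega\,2^{O(\sqrt{\lg(1/\omega)})}$. A loss of this form is necessary.
- In particular, if *each* player is told the other's answer, the optimal winning probability is $2^{-n/2+O(\sqrt n)}$. The best earlier bound, proved without any leakage, was $2^{-n/4}+2^{-n/2}$. The game with both leaks tolerates errors up to a sharp threshold of about $11\%$.
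- For Wiesner states, the game with both leaks is also exponentially hard.

The overlap method behind the earlier bounds fails once both answers leak. We use instead a factorisation of tripartite states and a matrix moment inequality for random subspaces.

## 1 Introduction

Quantum information cannot be copied, and MoE games turn this principle into bounds on which security proofs can rest [TFKW13]. A widely used game is built from subspace coset states [CLLZ21]. A referee, Alice, picks a subspace $a\subseteq\mathbb Z_2^n$ of dimension $n/2$ and strings $t,t'$ at random, and prepares
$$|a_{t,t'}\rangle=\frac1{\sqrt{|a|}}\sum_{u\in a}(-1)^{u\cdot t'}|t+u\rangle .$$
Bob and Charlie split this state with a channel of their choice and are separated. After learning $a$, Bob must name $t+a$ and Charlie must name $t'+a^\perp$.

Culf and Vidick [CV22] bounded the winning probability by $\sqrt e(\cos\frac\pi8)^n\approx 2^{-0.114n}$. Broadbent and Culf [BC23] proved the same bound for the *leaky* game, in which Charlie also learns Bob's answer, and built three interactive primitives on it. For the game without leakage, Schleppy and Soljanin [SS25] reached $O(2^{-n/4})$, and Beigi and Tomamichel [BT26] sharpened this to $2^{-n/4}+2^{-n/2}$. Handing the whole state to Bob wins with probability $2^{-n/2}$, and [BT26] leaves the gap between the two exponents open.

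We first observe that a single leak never helps the players (Proposition 3.1). A second leak does help, and the earlier methods do not handle it (Remark 3.2). We treat it as a special case of arbitrary interaction with both players.

### 1.1 Monogamy against arbitrary interactions

Let Alice run any interactive protocol with Bob, and another with Charlie. In these she may reveal whatever she likes about $a$ and the two cosets.

There are two obvious attacks. Measuring the state in the Hadamard basis reveals a vector of $t'+a^\perp$ and destroys $t$. Measuring in the computational basis does the opposite. Suppose Bob passes with probability at most $\omega=2^{-\ell}$ after the first attack, whatever its outcome, and the same holds for Charlie after the second. Our main result, Theorem 3.4, is that every attack passes both tests with probability at most
$$24\cdot 2^{2\sqrt{\ell+4}}\,\omega .$$
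The bound does not depend on $n$, on $\dim a$, or on the size of the players' systems. The factor in front of $\omega$ cannot be replaced by anything below $2^{\sqrt\ell-1}$ (Proposition 3.8).

### 1.2 The doubly leaky game

In the *doubly leaky* game, Bob is told $t'+a^\perp$ and Charlie is told $t+a$. For a uniformly random subspace, its optimal winning probability satisfies
$$\left(\tfrac{\ln2}2\,n-1\right)2^{-n/2}\;\le\;\mathfrak w^*\;\le\;24\cdot2^{-n/2+\sqrt{2n+16}} .$$
The upper bound also applies to the games of [CV22] and [BC23], where it improves on [BT26] for $n\ge68$. To our knowledge, no nontrivial bound was known with both leaks. We derive an entropic uncertainty relation, a sharp error threshold, and a secret sharing scheme with an uncloneable share.

The theorem of [BC23] also covers register subspaces, whose coset states are Wiesner states. For these we bound the doubly leaky game by $1.04\,e^{-n/64}$ (Theorem 4.5). We do not claim that this exponent is optimal, and we do not improve the one-leak bound for register subspaces.

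**Proof technique.** For register subspaces, we compare a fixed subspace with an average over exponentially many others. The leak may help Bob on any one of them, but not on most of them.

### 1.3 Main technique: factorising the shared state

We view a tripartite state as a family of matrices indexed by Alice's basis. A convex program then writes it as a sum of four terms. Each term is a positive weight times one common family $\eta$, which is bounded in both of Alice's bases. Two terms carry their weight on Bob's side, and on these Bob can do little. The other two play the same role for Charlie. The decomposition depends neither on $a$ nor on the tests.

It remains to control high moments of the sum of $\eta$ over a random subspace. The summands are far from independent, but their dependencies form a linear code, and we bound the contribution of each code one position at a time.

### 1.4 Further related work

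The bounds of [CV22, BC23, SS25, BT26] rest on pairwise overlaps of winning projectors, following [TFKW13]. Sharp error thresholds for the BB84 game without leakage appear in [BT26, ES26]. Decisional MoE properties without leakage are proved in [BBC26, ARS26] and, for coset states, in [BCG26]. Our theorem gives nothing for one-bit tests and does not imply those results. A splitting of the state into two branches is used in [BBC26], for unitarily invariant strategies.

Our factorisation extends the identity $x=\alpha u+u\beta$ used by Cadilhac [Cad18] for noncommutative Khintchine inequalities; see also [PR14]. We add a constraint in each of two conjugate bases. Our moment inequality is related to the noncommutative Khintchine and Rosenthal inequalities [Buc01, JX07]. Scalar moment bounds for random linear codes appear in [PB24, YL24]. The state spaces in Lemma 3.6 are those of the minimal trellis of a code [For88].

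### 1.5 Outline

Section 2 fixes notation. Section 3 proves the interactive MoE property. Section 4 treats the doubly leaky game, and Section 5 applies it to secret sharing.

## 2 Preliminaries

### 2.1 Registers and states

All registers are finite-dimensional, and $\lg$ is the base-two logarithm. We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_2$ for the Euclidean or Hilbert–Schmidt norm, and $[z]=|z\rangle\langle z|$. Expectations are uniform unless stated otherwise.

Let $V=\mathbb Z_2^n$ and $N=2^n$. We write a vector on $VBC$ as $\psi=\sum_z|z\rangle\otimes\psi(z)$ and regard each $\psi(z)$ as a $|B|\times|C|$ matrix. Then $E\otimes F$ acts as $\psi(z)\mapsto E\psi(z)F^T$. The components in the Hadamard basis are
$$\hat\psi(x)=N^{-1/2}\sum_z(-1)^{x\cdot z}\psi(z).$$
By Parseval's identity, the sums $\sum_z\psi(z)\psi(z)^\dagger$ and $\sum_z\psi(z)^\dagger\psi(z)$ are unchanged when $\psi$ is replaced by $\hat\psi$.

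### 2.2 Finite vector spaces and subspace coset states

Fix $1\le k\le n-1$, and set $K=2^k$ and $M=2^{n-k}$. For a subspace $a$ of dimension $k$, the state $|a_{t,t'}\rangle$ depends, up to sign, only on $t+a$ and $t'+a^\perp$. The $N$ pairs of cosets give an orthonormal basis. We take $t,t'$ uniform in $V$ and independent of $a$. The rescaled amplitudes of $\psi$ in this basis are
$$\psi^a_{t,t'}:=\sqrt N\,\langle a_{t,t'}|\psi\rangle=\sqrt M\sum_{u\in a}(-1)^{u\cdot t'}\psi(t+u)=\sqrt K\sum_{x\in t'+a^\perp}(-1)^{x\cdot t}\hat\psi(x).\tag{1}$$

A *register subspace* is one spanned by standard basis vectors. Its coset states hold $t$ in the computational basis on some qubits, and $t'$ in the Hadamard basis on the rest.

The number $\binom qj_2$ of $j$-dimensional subspaces of $\mathbb Z_2^q$ lies between $2^{j(q-j)}$ and $3.47\cdot2^{j(q-j)}$. Since $\sum_{i\in\mathbb Z}2^{-i^2}<2.13$, the space $\mathbb Z_2^{2p}$ has at most $8\cdot2^{p^2}$ subspaces in all.

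## 3 Interactive Coset State Monogamy-of-Entanglement Property

In this section, we prove our main result. Section 3.1 compares the guessing games. Section 3.2 states and proves the interactive property, Theorem 3.4. Section 3.3 shows that its loss is necessary.

### 3.1 Strong, leaky, and doubly leaky games

Let $A$ be a set of $k$-dimensional subspaces. The three games proceed as follows.

1. Alice samples $a\in A$ and $t,t'\in V$, and hands over $|a_{t,t'}\rangle$.
2. The players apply a channel $\Phi$ from $V$ to $BC$. Bob keeps $B$, Charlie keeps $C$, and they stop communicating.
3. Alice announces $a$. In the *strong* game she says nothing more. In the *leaky* game she gives $t+a$ to Charlie. In the *doubly leaky* game she also gives $t'+a^\perp$ to Bob.
4. The players win if Bob outputs $t+a$ and Charlie outputs $t'+a^\perp$.

As noted in [BC23], giving Charlie the true value $t+a$ is equivalent to giving him Bob's guess.

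**Proposition 3.1.** *For every $A$, the strong and leaky games have the same optimal winning probability.*

*Proof.* It suffices to simulate a leaky strategy in the strong game. The isometry $|z\rangle\mapsto|z\rangle|z\rangle$ maps
$$|a_{t,t'}\rangle\mapsto K^{-1/2}\sum_r|a_{t,t'+r}\rangle|a_{t,r}\rangle,$$
where $r$ runs over representatives of $V/a^\perp$. Apply the leaky strategy's channel to the first factor, and give the second to Charlie. Measuring it in the coset basis tells him $t+a$ and a uniform $r$. The players now face the leaky game for $|a_{t,t'+r}\rangle$, and Charlie subtracts $r$ from his answer. ∎

**Remark 3.2.** In the doubly leaky game, any two register subspaces of equal dimension can be won simultaneously with certainty. Pair each qubit whose basis changes from computational to Hadamard with one whose basis changes the other way. Measure the commuting observables $X\otimes Z$ and $Z\otimes X$ on each pair, measure the other qubits in their common basis, and broadcast the results. For either subspace, each pair reveals the sum of its bit of $t$ and its bit of $t'$, so the leaks complete both answers.

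Any two subspaces become register subspaces after a linear change of coordinates. So no strategy-independent overlap bound below $1$ holds for any pair.

### 3.2 The interactive MoE property

From here until Section 4.2, $A$ is the set of all $k$-dimensional subspaces. Replace steps 3 and 4 by two interactive protocols with independent coins, one between Alice and each player. Alice's input is $a$ and the two cosets. Once Bob's behaviour is fixed, the probability that Alice accepts is the expectation of an operator on $B$, and likewise for Charlie.

**Definition 3.3.** A *test* is a family of operators $0\le E^a_{t,t'}\le\mathbb 1$ that depends on $t,t'$ only through $t+a$ and $t'+a^\perp$. For tests $E$ on $B$ and $F$ on $C$, the *soundness errors* are
$$\omega_B=\max_{x\in V}\Big\|\mathop{\mathbb E}_{a,t}E^a_{t,x}\Big\|,\qquad\omega_C=\max_{z\in V}\Big\|\mathop{\mathbb E}_{a,t'}F^a_{z,t'}\Big\|.$$
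The *winning probability* of a channel $\Phi$ is
$$\mathfrak w=\mathop{\mathbb E}_{a,t,t'}\operatorname{Tr}\big[(E^a_{t,t'}\otimes F^a_{t,t'})\,\Phi(|a_{t,t'}\rangle\langle a_{t,t'}|)\big].$$

Thus $\omega_B$ is Bob's best chance of passing when the state has been measured in the Hadamard basis with the most favourable outcome $x$. The meaning of $\omega_C$ is the same for the computational basis.

**Theorem 3.4.** *Let $\ell\ge0$ and $\omega=2^{-\ell}$. If $\omega_B,\omega_C\le\omega$, then every channel satisfies*
$$\mathfrak w\le24\cdot2^{2\sqrt{\ell+4}}\,\omega .$$

The proof needs three lemmas. The first is the factorisation.

**Lemma 3.5.** *Let $\psi$ be a unit vector on $VBC$. There is a family of matrices $\eta$ such that, for all $x,z\in V$,*
$$\sum_u\eta(u)\eta(u)^\dagger\le\mathbb 1,\quad\sum_u\eta(u)^\dagger\eta(u)\le\mathbb 1,\quad\hat\eta(x)\hat\eta(x)^\dagger\le\tfrac2K\mathbb 1,\quad\eta(z)^\dagger\eta(z)\le\tfrac2M\mathbb 1,\tag{2}$$
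*and there are positive semidefinite $\alpha,\alpha_x$ on $B$ and $\beta,\beta_z$ on $C$ such that*
$$\psi=\alpha\eta+\xi+\eta\beta+\zeta,\qquad\hat\xi(x)=\alpha_x\hat\eta(x),\qquad\zeta(z)=\eta(z)\beta_z.\tag{3}$$
*Moreover, $\|\xi\|_2^2=\frac2K\sum_x\|\alpha_x\|_2^2$, $\;\|\zeta\|_2^2=\frac2M\sum_z\|\beta_z\|_2^2$, and*
$$\|\alpha\|_2^2+\|\beta\|_2^2+\tfrac12\|\xi\|_2^2+\tfrac12\|\zeta\|_2^2\le1.\tag{4}$$

*Proof.* Let $\eta$ maximise $2\operatorname{Re}\langle\eta|\psi\rangle$ subject to (2). The constraints are operator convex, the feasible set is compact, and $0$ is strictly feasible. Hence the Karush–Kuhn–Tucker conditions hold, with positive semidefinite multipliers $\alpha,\beta,\alpha_x,\beta_z$ for the four kinds of constraint. Stationarity of the Lagrangian is exactly (3). Complementary slackness gives
$$\alpha\sum_u\eta(u)\eta(u)^\dagger=\alpha,\qquad\alpha_x\hat\eta(x)\hat\eta(x)^\dagger=\tfrac2K\alpha_x,$$
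$$\beta\sum_u\eta(u)^\dagger\eta(u)=\beta,\qquad\beta_z\eta(z)^\dagger\eta(z)=\tfrac2M\beta_z.$$
So $\|\alpha\eta\|_2=\|\alpha\|_2$ and $\|\eta\beta\|_2=\|\beta\|_2$, and $\xi,\zeta$ have the stated norms.

Five of the six inner products among the terms of (3) are nonnegative. Three of them have the form $\operatorname{Tr}(X^\dagger PXQ)$ with $P,Q\ge0$, summed over an index:
$$\langle\alpha\eta|\eta\beta\rangle=\sum_z\operatorname{Tr}(\eta(z)^\dagger\alpha\eta(z)\beta),\qquad\langle\alpha\eta|\zeta\rangle=\sum_z\operatorname{Tr}(\eta(z)^\dagger\alpha\eta(z)\beta_z),$$
$$\langle\xi|\eta\beta\rangle=\sum_x\operatorname{Tr}(\hat\eta(x)^\dagger\alpha_x\hat\eta(x)\beta).$$
By slackness, two more are
$$\langle\alpha\eta|\xi\rangle=\tfrac2K\sum_x\operatorname{Tr}(\alpha\alpha_x),\qquad\langle\eta\beta|\zeta\rangle=\tfrac2M\sum_z\operatorname{Tr}(\beta\beta_z).$$
For the sixth, Cauchy–Schwarz and the first two constraints of (2) give
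$$\begin{aligned}|\langle\xi|\zeta\rangle|&=N^{-1/2}\Big|\sum_{x,z}(-1)^{x\cdot z}\operatorname{Tr}(\hat\eta(x)^\dagger\alpha_x\eta(z)\beta_z)\Big|\le N^{-1/2}\sum_{x,z}\|\alpha_x\eta(z)\|_2\,\|\hat\eta(x)\beta_z\|_2\\&\le N^{-1/2}\Big(\sum_x\|\alpha_x\|_2^2\Big)^{1/2}\Big(\sum_z\|\beta_z\|_2^2\Big)^{1/2}=\tfrac12\|\xi\|_2\|\zeta\|_2 .\end{aligned}$$
Expanding $\|\psi\|_2^2=1$ now yields (4). ∎

Call a matrix-valued function $g$ on $V$ *$k$-flat* if, for all $u,x\in V$,
$$\|g(u)\|\le2^{k/2},\qquad\mathop{\mathbb E}_v g(v)g(v)^\dagger\le\mathbb 1,\qquad\mathop{\mathbb E}_v g(v)^\dagger g(v)\le\mathbb 1,\qquad\Big\|\mathop{\mathbb E}_v(-1)^{x\cdot v}g(v)\Big\|\le2^{-k/2}.$$
If $g$ is $k$-flat, so is $g^\dagger$.

**Lemma 3.6.** *Let $g_1,\dots,g_q$ be $k$-flat, with sizes that allow them to be multiplied in order. Let $y_1,\dots,y_q\in\mathbb Z_2^k$ span a space of dimension $r$. For a uniformly random linear map $\Lambda:\mathbb Z_2^k\to V$,*
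$$\Big\|\mathop{\mathbb E}_\Lambda g_1(\Lambda y_1)\cdots g_q(\Lambda y_q)\Big\|\le2^{k(q/2-r)}.$$

*Proof.* Let $P_i=\operatorname{span}(y_1,\dots,y_i)$ and $Q_i=\operatorname{span}(y_{i+1},\dots,y_q)$. Fix a unit vector $\phi$ and define the random vectors
$$h_i=\mathbb E\big[g_{i+1}(\Lambda y_{i+1})\cdots g_q(\Lambda y_q)\phi\;\big|\;\Lambda|_{P_i}\big].$$
Then $h_q=\phi$, the vector $h_0$ is the expectation in the statement applied to $\phi$, and
$$h_{i-1}=\mathbb E\big[g_i(\Lambda y_i)h_i\;\big|\;\Lambda|_{P_{i-1}}\big].$$
The restrictions of $\Lambda$ to $P_i$ and $Q_i$ are independent given its restriction to $P_i\cap Q_i$. So $h_i$ depends only on $\Lambda|_{P_i\cap Q_i}$. Write $|h|^2=\mathbb E\|h\|_2^2$. There are four cases.

- *$y_i\in P_{i-1}$ and $y_i\in Q_i$.* The pointwise bound on $g_i$ gives $|h_{i-1}|\le2^{k/2}|h_i|$.

- *$y_i\notin P_{i-1}$ and $y_i\in Q_i$.* Given $\Lambda|_{P_{i-1}}$, the vector $u=\Lambda y_i$ is uniform. By Cauchy–Schwarz, $\|\mathbb E_ug_i(u)h_i\|_2^2\le\|\mathbb E\,g_ig_i^\dagger\|\,\mathbb E_u\|h_i\|_2^2$. So $|h_{i-1}|\le|h_i|$.

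- *$y_i\in P_{i-1}$ and $y_i\notin Q_i$.* Now $\Lambda y_i$ is uniform and independent of $h_i$. So $|h_{i-1}|^2\le\|\mathbb E\,g_i^\dagger g_i\|\,|h_i|^2\le|h_i|^2$.

- *$y_i\notin P_{i-1}$ and $y_i\notin Q_i$.* Let $R=P_{i-1}\cap Q_i$. If $P_i\cap Q_i=R$, then $h_{i-1}=(\mathbb E g_i)h_i$. Otherwise $P_i\cap Q_i=R\oplus\operatorname{span}(y_i+w)$ for some $w\in P_{i-1}$, and $w\notin R$ because $y_i\notin Q_i$. Fix $\Lambda|_R$. Then $h_i=H(\Lambda y_i+\Lambda w)$ for some function $H$, and $h_{i-1}=\mathbb E_ug_i(u)H(u+\Lambda w)$. Both $\Lambda y_i+\Lambda w$ and $\Lambda w$ are uniform. Convolution with $g_i$ has norm equal to the largest norm of a Fourier coefficient of $g_i$. In either case, $|h_{i-1}|\le2^{-k/2}|h_i|$.

So step $i$ contributes a factor $2^{k/2}$, multiplied by $2^{-k/2}$ if $y_i\notin P_{i-1}$ and again by $2^{-k/2}$ if $y_i\notin Q_i$. Each of these two events occurs for exactly $r$ indices. ∎

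**Lemma 3.7.** *Let $g$ be $k$-flat and let $G_a=2^{-k/2}\sum_{u\in a}g(u)$. For a uniform subspace $a$ of dimension $k\le n-1$ and every integer $p\ge1$,*
$$\Big\|\mathop{\mathbb E}_a(G_aG_a^\dagger)^p\Big\|\le2^{p^2+4}.$$

*Proof.* Let $G_\Lambda=2^{-k/2}\sum_{y\in\mathbb Z_2^k}g(\Lambda y)$. The map $\Lambda$ is injective with probability at least $1-2^{k-n}\ge\frac12$, and its image is then uniform. By positivity,
$$\mathop{\mathbb E}_a(G_aG_a^\dagger)^p\le2\mathop{\mathbb E}_\Lambda(G_\Lambda G_\Lambda^\dagger)^p.$$
Expand the last expectation as a sum over $k\times2p$ matrices $y$ with columns $y_1,\dots,y_{2p}$. By Lemma 3.6, its norm is at most $\sum_y2^{-k\operatorname{rank}y}$. At most $2^{kr}$ matrices have a given $r$-dimensional row space. So the sum is at most the number of subspaces of $\mathbb Z_2^{2p}$, which is at most $8\cdot2^{p^2}$. ∎

*Proof of Theorem 3.4.* For a vector $\psi$ on $VBC$, define the seminorm
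$$\|\psi\|_{E,F}^2=\mathop{\mathbb E}_{a,t,t'}\Big\|\sqrt{E^a_{t,t'}}\;\psi^a_{t,t'}\,\sqrt{F^a_{t,t'}}^{\,T}\Big\|_2^2 .$$
Coset states are real, so $\mathfrak w$ is the average of $\|\psi\|_{E,F}^2$ over a pure-state decomposition of the Choi state of $\Phi$. It therefore suffices to bound this quantity for a unit vector $\psi$. Decompose $\psi$ by Lemma 3.5, and set
$$p=\lceil\sqrt{\ell+4}\,\rceil,\qquad L=2^{(\ell+4)/p+p+1}\le4\cdot2^{2\sqrt{\ell+4}}.$$

*The term $\alpha\eta$.* Fix $t,t'$ and let $g(u)=\sqrt N(-1)^{u\cdot t'}\eta(t+u)$. By (1), $\eta^a_{t,t'}=K^{-1/2}\sum_{u\in a}g(u)$. The Fourier coefficients of $g$ are $\pm\hat\eta(x+t')$, so (2) shows that $g/\sqrt2$ is $k$-flat. With $Y=\eta^a_{t,t'}(\eta^a_{t,t'})^\dagger$, Lemma 3.7 gives $\|\mathbb E_aY^p\|\le2^{p^2+p+4}$.

Let $\rho=\alpha E^a_{t,t'}\alpha$. Then $0\le\rho\le\alpha^2$ and $\mathbb E\operatorname{Tr}\rho\le\omega\|\alpha\|_2^2$. Hölder's inequality, applied to the spectral distribution of $Y$ weighted by $\rho$, gives
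$$\|\alpha\eta\|_{E,\mathbb 1}^2=\mathbb E\operatorname{Tr}(\rho Y)\le(\mathbb E\operatorname{Tr}\rho)^{1-1/p}\big(\mathbb E\operatorname{Tr}(\alpha^2Y^p)\big)^{1/p}\le L\omega\|\alpha\|_2^2.\tag{5}$$

*The term $\xi$.* Define the operator
$$W^a_{t'}=K\sum_{x\in t'+a^\perp}\hat\eta(x)^\dagger\hat\eta(x)$$
on $C$, and let $\Pi=\Pi^a_{t'}$ project onto its eigenvalues that are at most $L$. Abbreviate $X=\xi^a_{t,t'}$, and split $XX^\dagger=X\Pi X^\dagger+X(\mathbb 1-\Pi)X^\dagger$.

By (1), $X\Pi$ is the product of the block row $(\alpha_x)_x$ and the block column $(\pm\sqrt K\hat\eta(x)\Pi)_x$, where $x$ runs over $t'+a^\perp$. The column has squared norm $\|\Pi W^a_{t'}\Pi\|\le L$. Hence $X\Pi X^\dagger\le L\sum_{x\in t'+a^\perp}\alpha_x^2$. A given $x$ lies in $t'+a^\perp$ with probability $1/K$, and in that case $E^a_{t,t'}=E^a_{t,x}$. Therefore
$$\mathbb E\operatorname{Tr}(E^a_{t,t'}X\Pi X^\dagger)\le\frac LK\sum_x\operatorname{Tr}\Big(\alpha_x^2\mathop{\mathbb E}_{a,t}E^a_{t,x}\Big)\le\frac{L\omega}2\|\xi\|_2^2.$$

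For the other part we bound $E$ by $\mathbb 1$. Averaging over $t$ removes the cross terms in (1). Since $\mathbb 1-\Pi^a_x\le(W^a_x/L)^{2p}$,
$$\mathbb E\operatorname{Tr}\big(X(\mathbb 1-\Pi)X^\dagger\big)=\sum_x\mathop{\mathbb E}_a\operatorname{Tr}\big(\hat\xi(x)(\mathbb 1-\Pi^a_x)\hat\xi(x)^\dagger\big)\le L^{-2p}\max_x\Big\|\mathop{\mathbb E}_a(W^a_x)^{2p}\Big\|\,\|\xi\|_2^2.$$
Now $W^a_x=M^{-1/2}\sum_{v\in a^\perp}g(v)$ for $g(v)=\sqrt M\,K\,\hat\eta(x+v)^\dagger\hat\eta(x+v)$. By (2),
$$0\le g\le2\sqrt M\,\mathbb 1,\qquad\mathbb Eg\le M^{-1/2}\mathbb 1.$$
So $\mathbb Eg^2\le2\cdot\mathbb 1$, and every Fourier coefficient of $g$ lies between $-\mathbb Eg$ and $\mathbb Eg$. Thus $g/2$ is $(n-k)$-flat. Lemma 3.7, applied to $a^\perp$, gives $\|\mathbb E_a(W^a_x)^{2p}\|\le2^{p^2+2p+4}$. This is at most $\omega L^{2p}$, because $L^{2p}=2^{2\ell+8+2p^2+2p}$. Adding the two parts and using $L\ge2$,
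$$\|\xi\|_{E,\mathbb 1}^2\le(L/2+1)\,\omega\|\xi\|_2^2\le L\omega\|\xi\|_2^2.\tag{6}$$

*The terms $\eta\beta$ and $\zeta$.* By (1), the map $\psi\mapsto\hat\psi^{\,T}$ exchanges $B$ with $C$, $a$ with $a^\perp$, $t$ with $t'$, and $K$ with $M$. It preserves the form of (2), and it turns these two terms into terms of the two kinds just treated. So
$$\|\eta\beta\|_{\mathbb 1,F}^2\le L\omega\|\beta\|_2^2,\qquad\|\zeta\|_{\mathbb 1,F}^2\le L\omega\|\zeta\|_2^2.\tag{7}$$

The seminorm $\|\cdot\|_{E,F}$ is at most each of $\|\cdot\|_{E,\mathbb 1}$ and $\|\cdot\|_{\mathbb 1,F}$. By the triangle inequality, (5)–(7), and Cauchy–Schwarz with (4),
$$\|\psi\|_{E,F}^2\le L\omega\big(\|\alpha\|_2+\|\beta\|_2+\|\xi\|_2+\|\zeta\|_2\big)^2\le6L\omega .\qquad∎$$

### 3.3 Necessity of the loss

**Proposition 3.8.** *Let $k=n/2$ and $1\le j\le k$. There are tests with $\omega_B=\omega_C=2^{-\ell}$ for some $\ell\ge j$, and a channel with $\mathfrak w\ge2^{\sqrt\ell-1}\,2^{-\ell}$.*

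*Proof.* Fix a subspace $b$ of dimension $k$. Bob sends a vector $s$ and Charlie sends a vector $s'$. Both tests reject unless $\dim(a\cap b)=j$, which happens with probability
$$\pi_j=2^{(k-j)^2}\binom kj_2^2\Big/\binom{2k}k_2\ge2^{-j^2-2}.$$
In that case Bob passes if $s+t\in a+b$, and Charlie passes if $s'+t'\in a^\perp+b^\perp$. Both spaces have codimension $j$, so $\omega_B=\omega_C=2^{-j}\pi_j$. Hence $j\le\ell\le j^2+j+2\le(j+1)^2$.

Let the channel measure in the basis $|b_{s,s'}\rangle$ and distribute $s$ and $s'$. A possible outcome has support meeting that of $|a_{t,t'}\rangle$ in both the computational and the Hadamard basis. So both membership conditions hold, and $\mathfrak w=\pi_j=2^j2^{-\ell}$. ∎

## 4 The Doubly Leaky Monogamy-of-Entanglement Property

In this section, we return to the guessing game with both leaks. Section 4.1 treats all subspaces, and Section 4.2 treats register subspaces.

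### 4.1 Optimal exponent, uncertainty relation, and robustness

**Theorem 4.1.** *Let $\ell=\min(k,n-k)$. Over all $k$-dimensional subspaces, the strong, leaky, and doubly leaky games each have optimal winning probability between $2^{-\ell}$ and $24\cdot2^{-\ell+2\sqrt{\ell+4}}$.*

*Proof.* For the lower bound, give the whole state to the player with the longer answer and let the other guess. For the upper bound, it suffices to treat the doubly leaky game. Bob's measurement depends only on $a$ and $t'+a^\perp$, so its elements average to $\mathbb 1/M$ over $t$. Thus $\omega_B=1/M$, and likewise $\omega_C=1/K$. Apply Theorem 3.4. ∎

Other forms of help are handled in the same way. Suppose each player may also make $q$ quantum queries to an oracle that recognises his own answer. A search among $D$ items with $q$ queries succeeds with probability at most $(2q+1)^2/D$ [Zal99]. So Theorem 3.4 applies with $\omega=\min\{1,(2q+1)^22^{-\ell}\}$.

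From now on $k=n/2$. With both leaks, some growing prefactor is unavoidable.

**Proposition 4.2.** *The doubly leaky game can be won with probability at least $(\frac{\ln2}2n-1)2^{-n/2}$.*

*Proof.* Let $D=2^{n/2}$ and fix a state $\phi$. Measure the POVM with elements $N^{-1}X^uZ^v|\phi\rangle\langle\phi|Z^vX^u$ and broadcast $(u,v)$. Given $a$, the pair of cosets of $t+u$ and $t'+v$ has distribution $p_a(s,s')=|\langle a_{s,s'}|\phi\rangle|^2$.

The players agree on a bijection $f_a:V/a\to V/a^\perp$. Each answers on the assumption that $f_a$ maps the coset of $t+u$ to that of $t'+v$. They win with probability $\mathbb E_a\sum_sp_a(s,f_a(s))$.

For Haar-random $\phi$, the $D\times D$ array $p_a$ is an array of independent standard exponential variables divided by their sum. That sum has mean $D^2$ and is independent of $p_a$. Choose $f_a$ greedily, row by row. The maximum of $j$ exponential variables has mean at least $\ln j$. So the expected winning probability is at least $D^{-2}\ln D!\ge(\ln D-1)/D$, and some $\phi$ attains this. ∎

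We do not determine the prefactor between $\Omega(n)$ and $2^{O(\sqrt n)}$.

Next, let $\rho_{ATT'BC}$ be the state after splitting, where $A,T,T'$ hold the subspace and the two cosets. As in [BC23], each min-entropy below is minus the logarithm of a guessing probability.

**Corollary 4.3** (Doubly leaky entropic uncertainty relation). *For every measurement $\mathcal M$ that Bob uses to guess $T$,*
$$H_{\min}(T|\mathcal M(AT'B))_\rho+H_{\min}(T'|ATC)_{\rho_{|(\mathcal M(AT'B)=T)}}\ge\tfrac n2-\sqrt{2n+16}-5.$$

*Proof.* The left side is minus the logarithm of the winning probability of $\mathcal M$ together with Charlie's best measurement. Apply Theorem 4.1. ∎

The relation in [BC23] has leading term $0.114n$ and does not give $T'$ to Bob. The coefficient $\frac12$ is optimal.

In the *$\gamma$-robust* doubly leaky game, each player outputs a vector that need only lie within Hamming distance $\gamma n$ of his coset. Let $U$ be the Hamming ball of radius $\gamma n$, and let $\mu=|U|2^{-n/2}$.

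**Corollary 4.4.** *The optimal winning probability of the $\gamma$-robust game is at least $\mu/(1+\mu)$. If $\mu\le1$, it is at most $24\cdot2^{\sqrt{2n+16}}\mu$.*

*Proof.* A fixed answer is accepted for at most a fraction $\mu$ of the values of $t$, and likewise for $t'$. So Theorem 3.4 applies with $\omega=\mu\ge2^{-n/2}$.

For the lower bound, let Charlie measure the whole state in the Hadamard basis, and let Bob output $0$. They win if $Z=|U\cap(t+a)|$ is nonzero. A fixed nonzero vector lies in $a$ with probability at most $2^{-n/2}$, so $\mathbb EZ=\mu$ and $\mathbb EZ^2\le\mu+\mu^2$. Hence $\Pr[Z>0]\ge\mu/(1+\mu)$. ∎

For $\gamma\le\frac12$ we have $\mu=2^{(h(\gamma)-1/2)n+o(n)}$, where $h$ is the binary entropy. So the winning probability decays with exact exponent $\frac12-h(\gamma)$ when $h(\gamma)<\frac12$, and tends to $1$ when $h(\gamma)>\frac12$. The threshold is $\gamma\approx11\%$.

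### 4.2 Register subspaces

**Theorem 4.5.** *Over the register subspaces of dimension $n/2$, the doubly leaky game has optimal winning probability at most $\frac4{\sqrt{15}}\,e^{-n/64}$.*

Let $m=n/2$. Index each subspace by the set $\Theta$ of the $m$ qubits that hold $t$. By Naimark's theorem, we may take all measurements to be projective. Write $B^{\Theta,t'}_t$ and $C^{\Theta,t}_{t'}$ for Bob's and Charlie's projectors, and set
$$Q_\Theta=\sum_{t,t'}[a_{t,t'}]\otimes B^{\Theta,t'}_t\otimes\mathbb 1,\qquad R_\Theta=\sum_{t,t'}[a_{t,t'}]\otimes\mathbb 1\otimes C^{\Theta,t}_{t'},$$
where the sums run over cosets. These are commuting projectors. Passing to the Choi state shows that the winning probability is at most $\lambda=\|\mathbb E_\Theta Q_\Theta R_\Theta\|$. The next lemma replaces the overlap bound that Remark 3.2 rules out.

**Lemma 4.6.** *Fix $\Theta$ and $I\subseteq\Theta$ with $|I|=j$. Let $\bar Q=\mathbb E_JQ_{(\Theta\setminus I)\cup J}$, where $J$ is a uniform $j$-element subset of $\Theta^c$. Then*
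$$\|\bar QR_\Theta\|^2\le\Big(\frac{1+j/m}2\Big)^j.$$

*Proof.* Both operators are block diagonal in the computational basis of the qubits $\Theta\setminus I$, so we fix one block. Write $|\hat x\rangle$ for Hadamard basis vectors. For each $J$,
$$Q_{(\Theta\setminus I)\cup J}=\sum_{z,w}[z]_J\otimes[\hat w]_{\Theta^c\setminus J}\otimes D^w_z,$$
where the $D^w_z$ are positive operators on $B$ and the qubits $I$, with $\sum_zD^w_z\le\mathbb 1$.

Consider the $(x',x)$ block of this operator in the Hadamard basis of $\Theta^c$. It vanishes unless $x+x'$ is supported in $J$. Otherwise it has the form $2^{-j}\sum_z\pm D^w_z$, which has norm at most $2^{-j}$. Hence
$$\|\bar Q_{x',x}\|\le2^{-j}\pi(x+x'),\qquad\pi(e):=\Pr[\operatorname{supp}e\subseteq J]\le(j/m)^{|e|}.$$

Let $\phi$ lie in the range of $R_\Theta$. Write $\phi=\sum_y\phi^y$ according to the computational basis value $y$ on $I$, and write $\phi^y=\sum_x|\hat x\rangle\phi^y_x$. Fixing $y$ fixes Charlie's measurement, and $\phi^y_x$ lies in the range of his projector for outcome $x$. These projectors are mutually orthogonal and commute with every $\bar Q_{x',x}$. So
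$$\|\bar Q\phi^y\|_2^2=\sum_{x,x'}\|\bar Q_{x',x}\phi^y_x\|_2^2\le4^{-j}\sum_e\pi(e)^2\,\|\phi^y\|_2^2.$$
Cauchy–Schwarz over the $2^j$ values of $y$ gives $\|\bar Q\phi\|_2^2\le2^{-j}\sum_e\pi(e)^2\|\phi\|_2^2$. Finally,
$$\sum_e\pi(e)^2=\mathop{\mathbb E}_J\sum_{\operatorname{supp}e\subseteq J}\pi(e)\le(1+j/m)^j.\qquad∎$$

*Proof of Theorem 4.5.* Let $\psi$ be a unit eigenvector of $\mathbb E_\Theta Q_\Theta R_\Theta$ with eigenvalue $\lambda$, and let $\psi_\Theta=Q_\Theta R_\Theta\psi$. Then $\mathbb E\psi_\Theta=\lambda\psi$ and $\mathbb E\|\psi_\Theta\|_2^2=\lambda$. For independent $\Theta,\Theta'$,
$$\lambda^2=\mathbb E\langle\psi_\Theta|\psi_{\Theta'}\rangle\le\mathbb E\,\|Q_{\Theta'}\psi_\Theta\|_2\,\|\psi_{\Theta'}\|_2.$$
Condition on $j=|\Theta\setminus\Theta'|$. Each of $\Theta,\Theta'$ remains uniform, and Lemma 4.6 gives
$$\mathbb E\|Q_{\Theta'}\psi_\Theta\|_2^2=\mathbb E\langle\psi_\Theta|\bar QR_\Theta|\psi_\Theta\rangle\le\lambda\Big(\frac{1+j/m}2\Big)^{j/2}.$$
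Apply Cauchy–Schwarz for each $j$, and then use $(1+\delta)/2\le e^{-(1-\delta)/2}$:
$$\lambda\le\mathop{\mathbb E}_j\Big(\frac{1+j/m}2\Big)^{j/4}\le e^{-m/32}\mathop{\mathbb E}_j\exp\frac{(j-m/2)^2}{8m}.$$
Here $j$ is hypergeometric, so $\mathbb Ee^{s(j-m/2)}\le e^{s^2m/8}$ for all real $s$ [Hoe63]. Take $s=g/(2\sqrt m)$ with $g$ a standard Gaussian, and average over $g$. This bounds the last expectation by $\mathbb Ee^{g^2/32}=4/\sqrt{15}$. ∎

## 5 Secret Sharing with an Uncloneable Share

In this section, we give an application that uses both leaks. It differs from the uncloneable secret sharing of [AGLL24] in that only one share is quantum.

**Definition 5.1.** Consider a scheme that encodes a message into two classical shares and one quantum share. It is *correct* if any two shares recover the message, and *private* if each share alone is independent of the message. It is *$\delta$-uncloneable* if, for a uniform message and any splitting of the quantum share between the isolated holders of the classical shares, both output the message with probability at most $\delta$. The splitting acts on the quantum share alone.

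**Protocol 5.2.** Let $n=2\ell$. For each $\ell$-dimensional subspace $a$, label the cosets of $a$ and of $a^\perp$ by $\mathbb Z_2^\ell$. To share $s\in\mathbb Z_2^\ell$, sample $a$ and labels $t,t'$ uniformly, and set $c=s+t+t'$. The shares are $(a,c,t')$, $(a,c,t)$, and $|a_{t,t'}\rangle$.

**Proposition 5.3.** *Protocol 5.2 is correct, private, and $24\cdot2^{-\ell+2\sqrt{\ell+4}}$-uncloneable.*

*Proof.* Any two shares determine $c$, $t$, and $t'$, by a measurement in the coset basis if needed. In each classical share the missing label masks $s$, and the quantum share does not depend on $s$.

For uniform $s$, the string $c$ is independent of $(a,t,t')$. The first holder outputs $s$ exactly when he guesses $t$, and the second exactly when he guesses $t'$. This is the doubly leaky game, so Theorem 4.1 applies. ∎

The exponent is optimal, since the holders can always agree on a guess and succeed with probability $2^{-\ell}$.
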